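\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\co}{\mathcal O}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Log}{Log}

\title[Universal quadratic forms of bounded rank]
{Finiteness of number fields with a universal quadratic form of given rank
in every degree other than 2 and 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

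\begin{document}

\begin{abstract}
Let $d=3$ or $d\ge5$. We prove that for every $r$ only finitely many totally real
number fields of degree $d$ admit a universal quadratic lattice of rank at most $r$.
The same holds for orders, and for orders the degrees $2$ and $4$ are true exceptions.
In degree $4$, the number of such fields with discriminant at most $X$ is $O(X^\eps)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\co$ be an order in a totally real number field $K$, and let $\co^+$ be its set
of totally positive elements. A \emph{quadratic $\co$-lattice of rank $r$} is a finitely
generated $\co$-module $\Lambda$ spanning $K^r$, together with a totally positive definite
quadratic form $Q$ on $K^r$ such that $Q(\Lambda)\subset\co$. It need not be free or
classical. It is \emph{universal} if $Q(\Lambda)\supset\co^+$.

For an integer $\kappa\ge1$, let $m_\kappa(\co)$ be the least rank of a quadratic
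$\co$-lattice with $Q(\Lambda)\supset\kappa\co^+$ (or $\infty$ if there is none). Thus
$m(K):=m_1(\co_K)$ is the least rank of a universal lattice over the ring of integers.

\subsection*{Previous results}
Blomer and Kala \cite{BK,Ka1} showed that $m(K)$ is unbounded for real quadratic fields,
and Yatsyna \cite{Ya1} did so for cubic fields. Kala \cite{Ka2} proved that if $2\mid d$
or $3\mid d$, then for each $r$ there are \emph{infinitely many} totally real fields of
degree $d$ with $m(K)>r$. Dole\v z\'alek \cite{Do} extended his method. Recently Yatsyna
\cite{Ya2} obtained the same conclusion for every $d\ge2$, by proving
$m(K)\gg_d\disc_K^{1/4}$ for the real cyclic fields of prime conductor.

Much less was known about general fields of a given degree. Kala, Yatsyna and \.Zmija
\cite{KYZ} proved that the real quadratic fields with $m(K)\le r$ have density zero, and
Man \cite{Man} proved an analogue for multiquadratic fields. Oller \cite{Ol} bounded $m(K)$
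below by a power of the discriminant for cubic fields with units of all signatures, for
almost all cubic fields of unit signature rank $2$, and for primitive fields whose
codifferent has a totally positive generator.

Finiteness among \emph{all} fields of a given degree was known only for small ranks: for
$r=3$ in each degree by Kala and Yatsyna \cite{KY}, and for $r\le7$ in degree $2$ by Kim,
Kim and Park \cite{KKP}. For classical ternary forms it holds even without fixing the
degree; this is Kitaoka's conjecture, proved by Kala, Kominers, Oller and Yatsyna
\cite{KKOY}. In the other direction, B.~M.~Kim \cite{Kim} found infinitely many real
quadratic fields with $m(K)\le8$.

\subsection*{New results}
We replace ``infinitely many'' in the theorems of Kala and Yatsyna by ``all but finitely
many''. There is no hypothesis on the units, the codifferent, the subfields or the Galois
group.

\begin{theorem}\label{thm:main}
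Let $d=3$ or $d\ge5$. For every $r$, there are only finitely many totally real number
fields $K$ of degree $d$ with $m(K)\le r$. Equivalently, $m(K)\to\infty$ as
$\disc_K\to\infty$ among totally real fields of degree $d$.

More generally, for all $r$ and $\kappa$ there are only finitely many totally real orders
$\co$ of degree $d$ with $m_\kappa(\co)\le r$.
\end{theorem}

\begin{theorem}\label{thm:quartic}
Fix $r$ and $\kappa$, and let $\mathcal K$ be the set of totally real quartic fields $K$
with $m_\kappa(\co_K)\le r$.
\begin{enumerate}
\item[(a)] There is a finite set of real quadratic fields such that all but finitely many
$K\in\mathcal K$ contain one of them.
\item[(b)] For every $\eps>0$, we have
$\#\{K\in\mathcal K:\disc_K\le X\}\ll_{r,\kappa,\eps}X^\eps$.
\end{enumerate}
\end{theorem}

There are $\gg X^{1/2}$ totally real quartic fields of discriminant at most $X$ (consider
$\Q(\sqrt5,\sqrt n)$). So these theorems and \cite{KYZ} show that the fields with
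$m(K)\le r$ have density zero in every degree $d\ge2$. The next result explains why degree
$4$ is excluded from Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:example}
Infinitely many totally real quartic orders admit a universal diagonal form of rank $12$.
\end{theorem}

In view of Kim's examples, finiteness for orders therefore holds for all $r$ \emph{if and
only if} $d\notin\{2,4\}$.

Our proof uses compactness and gives no rate of growth for $m(K)$, so it does not recover
the explicit bounds of \cite{Ol,Ya2} for their families. We also do not decide whether
infinitely many \emph{maximal} quartic orders have bounded rank; see
Remark~\ref{rem:maximal}.

\subsection*{Method}
We forget the multiplication of $\co$ and regard it as a lattice in $\R^d$ whose positive
points are values of a nonnegative quadratic map in boundedly many variables. This property
is invariant under positive diagonal matrices. It also passes to limits, and such a limit
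can be approached only through matrices with nonnegative entries (Lemma~\ref{lem:limit}).

Suppose that such lattices degenerate. Then some limit has a rational coordinate subspace;
let $h$ be the least positive codimension that occurs. An isolation argument gives $h\le2$,
and the sign condition gives $d=2h$.

Several ingredients have well-known sources. Composing $Q$ with a positive integral linear
form is the trace method of \cite{Ya1}, and bounding Gram matrices is as in \cite{BK,Ka2}.
The matrix decomposition in Proposition~\ref{prop:flag} is a variant of Margulis's
observation that every diagonal orbit meets a fixed compact set (see \cite{TW}).
Proposition~\ref{prop:isolation} adapts the isolation argument of Cassels and
Swinnerton-Dyer \cite{CSD}; see also \cite{LW}.

\section{Admissible lattices}

\subsection*{Notation}
From now on a \emph{lattice} is a full lattice in Euclidean space, usually $\R^d$. We write
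$\lambda_1\le\dots\le\lambda_d$ for its successive minima. Convergence $L_n\to L$ means
that $L_n=g_nL$ with $g_n\to1$ in $\GL_d(\R)$; the successive minima are continuous. A
subspace is \emph{$L$-rational} if it is spanned by vectors of $L$.

Inequalities for vectors and matrices are entrywise, and $L^+=L\cap\R_{>0}^d$. Let $A$ be
the group of all diagonal matrices with positive diagonal entries. For
$I\subset[d]=\{1,\dots,d\}$, let $\R^I$ be the span of the coordinate vectors $\ee_i$,
$i\in I$, let $\pi_I$ be the projection onto it, and let $I^c=[d]\setminus I$.

We use Minkowski's second theorem, Mahler's compactness criterion, and two standard facts
from reduction theory (see \cite[Ch.~V]{Ca1} and \cite[Ch.~12]{Ca2}).
\begin{enumerate}
\item[(R1)] If independent vectors $x_1,\dots,x_d\in L$ attain the successive minima, then
$L$ has a basis $b_1,\dots,b_d$ with $b_i\in\R x_1+\dots+\R x_i$ and $|b_i|\ll_d\lambda_i$.
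\item[(R2)] A positive definite quadratic form $F$ on $\Z^N$, written in a
Minkowski-reduced basis, satisfies $F(y)\gg_N\sum_iF(\ee_i)y_i^2$.
\end{enumerate}

A \emph{quadratic map} $q\colon\Z^N\to L$ is a map $q(y)=\sum_{i\le j}y_iy_jc_{ij}$ with
$c_{ij}\in L$. Fix positive integers $R$ and $\kappa$.

\begin{defn}
A lattice $L\subset\R^d$ is \emph{admissible}, or \emph{$(R,\kappa)$-admissible}, if there
is a quadratic map $q\colon\Z^N\to L$ with $N\le R$ and
\[
\kappa L^+\subset q(\Z^N)\subset\R_{\ge0}^d .
\]
It is \emph{irrational} if no proper $L$-rational subspace contains a coordinate vector.
\end{defn}

Both properties are preserved by $A$ and by permutations of the coordinates.

Embed a totally real order $\co\subset K$ of degree $d$ in $\R^d$ by the real embeddings.
If $m_\kappa(\co)\le r$, then $\co$ is $(rd,\kappa)$-admissible, because an $\co$-lattice
of rank at most $r$ is a free $\Z$-module of rank at most $rd$. Moreover $\co$ is
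irrational: a proper rational subspace is orthogonal to some nonzero element of $K$, and
such an element has no zero coordinate. We shall prove the following.

\begin{theorem}\label{thm:geom}
Fix $d\ge3$, $R$ and $\kappa$. If $d\ne4$, then $\lambda_d/\lambda_1$ is bounded on the set
of irrational admissible lattices in $\R^d$. If $d=4$, then $\lambda_2/\lambda_1$ is
bounded on this set.
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{thm:main} and \ref{thm:quartic}\textup{(a)}]
Since $1\in\co$, we have $\lambda_1(\co)\le\sqrt d$. There are only finitely many algebraic
integers of degree at most $d$ whose conjugates are bounded by a given constant. If
$d\ne4$, Theorem~\ref{thm:geom} and (R1) show that $\co$ has a basis drawn from a fixed
finite set.

If $d=4$, then $\co_K$ contains an element $\beta\notin\Q$ from a fixed finite set. Either
$K=\Q(\beta)$, or $\Q(\beta)$ is a quadratic subfield of $K$.
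\end{proof}

Quadratic maps enter the proof of Theorem~\ref{thm:geom} only through the next two lemmas.

\begin{lemma}\label{lem:limit}
Let $L$ be a lattice and let $g_n\to1$ in $\GL_d(\R)$. If every $g_nL$ is admissible, then
$L$ is admissible and $g_n\ge0$ for all sufficiently large $n$.
\end{lemma}

\begin{proof}
It suffices to prove that $L$ is admissible and that $g_n\ge0$ along some subsequence,
since this can then be applied to any subsequence.

Put $C_n=g_n^{-1}\R^d_{\ge0}$. There are quadratic maps $q_n\colon\Z^{N_n}\to L$, with
$N_n\le R$, whose values lie in $C_n$ and include $\kappa x$ for every $x\in L$ in the
interior of $C_n$. Choose a linear form $\psi$ on $\R^d$ with positive coefficients and
$\psi(L)\subset\Z$. There is $c>0$ such that $|x|\le c\,\psi(x)$ on $C_n$ for all large
$n$. The integral quadratic forms $F_n=\psi\circ q_n$ therefore satisfy
\begin{equation}\label{eq:dom}
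|q_n(y)|\le cF_n(y).
\end{equation}
By homogeneity and continuity this holds for all real $y$, so $F_n$ is positive
semidefinite.

If $y_0$ lies in the radical of $F_n$, then the polynomial $t\mapsto q_n(y+ty_0)$ is
bounded by \eqref{eq:dom}, and hence constant. The radical is a rational subspace, so we
may divide by it and assume that $F_n$ is positive definite. We may also assume that $F_n$
is Minkowski-reduced.

Pass to a subsequence on which $N_n$ is constant and each sequence $F_n(\ee_i)$ is either
bounded or tends to infinity. Let $M$ be the $\Z$-span of the $\ee_i$ of the first kind.
For $\ee_i,\ee_j\in M$, the vectors $q_n(\ee_i)$ and $q_n(\ee_i+\ee_j)$ of $L$ are bounded,
by \eqref{eq:dom} and the Cauchy--Schwarz inequality. So on a further subsequence,
$q_n|_M$ is a fixed quadratic map $q$.

Let $x\in L^+$. For large $n$ it is interior to $C_n$, so $\kappa x=q_n(y_n)$ for some
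integral $y_n$. Since $F_n(y_n)=\kappa\psi(x)$ does not depend on $n$, (R2) forces
$y_n\in M$ for large $n$. Thus $\kappa x\in q(M)$, and we obtain
\[
\kappa L^+\subset q(M)\subset C_n\qquad\text{for every $n$ in the subsequence.}
\]
Letting $n\to\infty$ gives $q(M)\subset\R_{\ge0}^d$, so $L$ is admissible. The rays through
$L^+$ are dense in $\R^d_{\ge0}$, so we also get $\R_{\ge0}^d\subset C_n$. This says that
$g_n\ge0$.
\end{proof}

\begin{lemma}\label{lem:count}
For every lattice $L$, the set of $g\in\GL_d(\R)$ such that $gL$ is admissible is a union
of countably many cosets $Ag$.
\end{lemma}

\begin{proof}
If $gL$ is admissible, then the cone $g^{-1}\R^d_{\ge0}$ is the closure of
$\R_{\ge0}\cdot q(\Z^N)$ for a quadratic map $q\colon\Z^N\to L$. There are countably many
such maps. The cone determines $g$ up to left multiplication by $A$ and by permutation
matrices.
\end{proof}

Let $\mathcal T$ be the set of irrational admissible lattices, which we may assume is
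nonempty, and let $\Omega$ be its closure. Then $\Omega$ is invariant under $A$ and under
permutations of the coordinates. By Lemma~\ref{lem:limit}, it consists of admissible
lattices.

\section{Degenerating sequences}

Every sequence of lattices has a subsequence $(L_n)$ with the following two properties, in
which case we call it \emph{regular}.
\begin{itemize}
\item There are integers $0=k_0<k_1<\dots<k_\ell=d$ such that
$\lambda_{k+1}(L_n)/\lambda_k(L_n)$ tends to infinity for $k=k_1,\dots,k_{\ell-1}$ and is
bounded for all other $k$. We call $k_1,\dots,k_{\ell-1}$ the \emph{gaps}.
\item For $1\le s\le\ell$, the span $V_n^s$ of the vectors of $L_n$ of length at most
$\lambda_{k_s}(L_n)$ has dimension $k_s$ and converges to a subspace $V^s$.
\end{itemize}
Put $V^0=0$. Call $I\subset[d]$ a \emph{basis set} for a subspace $V$ if
$\pi_I\colon V\to\R^I$ is an isomorphism. An \emph{adapted chain} is a chain
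$\emptyset=I_0\subset I_1\subset\dots\subset I_\ell=[d]$ in which $I_s$ is a basis set for
$V^s$.

Every basis set for $V^s$ contains one for $V^{s-1}$ and is contained in one for $V^{s+1}$.
Hence adapted chains exist, and any nested pair of basis sets for $V^{s-1}$ and $V^s$ is
part of one.

\begin{prop}\label{prop:flag}
Let $(L_n)$ be a regular sequence in $\Omega$, and let $(I_s)$ be any adapted chain.
\begin{enumerate}
\item[(a)] There is $L\in\Omega$ such that all the subspaces $\R^{I_s}$ are $L$-rational.
\item[(b)] For $i\in I_s\setminus I_{s-1}$, the vector $p^i\in V^s$ with
$\pi_{I_s}(p^i)=\ee_i$ satisfies $p^i\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Permute the coordinates so that $I_s=\{1,\dots,k_s\}$, and divide matrices into blocks
according to the sets $I_s\setminus I_{s-1}$. The matrix $P$ with columns $p^i$ is block
lower triangular with identity diagonal blocks. For large $n$, define $P_n$ in the same way
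from the spaces $V_n^s$. Then $P_n\to P$ and $P_n\R^{I_s}=V_n^s$. Let $D_n\in A$ act on the
$s$-th block as the scalar $\mu_{s,n}=\lambda_{k_s}(L_n)$.

Let the columns of $B_n$ be a basis of $L_n$ as in (R1), and put
$H_n=D_n^{-1}P_n^{-1}B_n$. The first $k_s$ columns of $B_n$ span $V_n^s$, so $H_n$ is block
upper triangular. The columns of $B_n$ in the $s$-th block have length $O(\mu_{s,n})$, so
the diagonal blocks of $H_n$ are bounded. Minkowski's second theorem gives
$|\det H_n|\asymp1$.

Subtract from each column of $H_n$ integer combinations of the columns in earlier blocks,
working upwards from the diagonal. Since the diagonal blocks are bounded and invertible,
this makes all entries of $H_n$ bounded, and it only changes the basis of $L_n$. After
passing to a subsequence, we have
\[
L_n=P_nD_nH_n\Z^d,\qquad H_n\to H,
\]
where $H$ is invertible and block upper triangular.

Put $L=H\Z^d$ and $E_n=H_nH^{-1}$. Then $E_n$ is block upper triangular, $E_n\to1$, and
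\[
D_n^{-1}L_n=g_nL,\qquad g_n=(D_n^{-1}P_nD_n)E_n .
\]
For $s>t$, the $(s,t)$ block of $D_n^{-1}P_nD_n$ is that of $P_n$ multiplied by
$\mu_{t,n}/\mu_{s,n}\to0$. Thus $g_n\to1$ and $L\in\Omega$, which proves (a).

By Lemma~\ref{lem:limit}, $g_n\ge0$ for large $n$. Therefore
\[
P_n\,(D_nE_nD_n^{-1})=D_ng_nD_n^{-1}\ge0 .
\]
For $s\le t$, the $(s,t)$ block of $D_n(E_n-1)D_n^{-1}$ is that of $E_n-1$ multiplied by
$\mu_{s,n}/\mu_{t,n}\le1$, and the other blocks vanish. So $D_nE_nD_n^{-1}\to1$. In the
limit we get $P\ge0$, which is (b).
\end{proof}

\section{Quotients and isolation}

Call a nonempty set $J\subset[d]$ a \emph{quotient set} of $L$ if $\R^{J^c}$ is
$L$-rational. Then $\pi_J(L)$ is a lattice in $\R^J$. The set $[d]$ is always a quotient
set; the others are called \emph{proper}. Put
\[
T_J=\{a\in A:\ \det a=1,\ a_{ii}=1\text{ for }i\notin J\}\cong\R^{|J|-1}.
\]
A quotient set $J$ is \emph{bounded} if the orbit $T_J\,\pi_J(L)$ is relatively compact in
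the space of lattices in $\R^J$.

Let $J$ be a proper quotient set of $L$, put $k=d-|J|$, and let $a_\eps\in A$ multiply the
coordinates in $J^c$ by $\eps$ and fix the others. As $\eps\to0$,
\begin{equation}\label{eq:contract}
\lambda_k(a_\eps L)\to0,\qquad
\lambda_{k+i}(a_\eps L)\to\lambda_i(\pi_JL)\quad(1\le i\le|J|).
\end{equation}
Indeed, the upper bounds follow by taking a basis of $L\cap\R^{J^c}$ together with lifts of
vectors attaining the minima of $\pi_JL$. For the lower bound, the projections of $k+i$
independent vectors span a space of dimension at least $i$.

\begin{lemma}\label{lem:unbounded}
Let $J$ be a proper quotient set of $L\in\Omega$ that is not bounded. Then some lattice in
$\Omega$ has quotient sets $J_1\subsetneq J_2$ with $|J_2|=|J|$.
\end{lemma}

\begin{proof}
By Mahler's criterion and Minkowski's second theorem, there are $t_n\in T_J$ and
$1\le i<|J|$ such that $\lambda_{i+1}/\lambda_i\to\infty$ along $\pi_J(t_nL)$. By
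\eqref{eq:contract}, if $\eps_n\to0$ fast enough, then a regular subsequence of
$a_{\eps_n}t_nL$ has gaps at $k=d-|J|$ and at $k+i$. Apply Proposition~\ref{prop:flag}(a).
\end{proof}

\begin{lemma}\label{lem:periodic}
Let $J$ be a bounded proper quotient set of $L\in\Omega$ with $|J|\ge2$. Then there is
$L'\in\Omega$ such that
\begin{enumerate}
\item[(a)] $L'\supset L\cap\R^{J^c}$;
\item[(b)] the stabilizer $\Gamma$ of $L'$ in $T_J$ is discrete and cocompact;
\item[(c)] $\R^J$ is $L'$-rational.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T=T_J$ and $M=L\cap\R^{J^c}$. For $t\in T$ we have
$\lambda_1(tL)\ge\min\{\lambda_1(M),\lambda_1(t\pi_JL)\}$. So the closure of $TL$ is
compact by Mahler's criterion. All its members lie in $\Omega$, contain $M$, and have the
same covolume. By Zorn's lemma it contains a minimal nonempty closed $T$-invariant set $Z$.

By Lemma~\ref{lem:count}, $Z$ meets only countably many $A$-orbits. Suppose that $L_1$ and
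$aL_1$ both lie in $Z$, where $a\in A$. Then $\det a=1$. Also $a$ preserves $\Q M$, because
$M$ has finite index in both $L_1\cap\R^{J^c}$ and $a(L_1\cap\R^{J^c})$. This leaves
countably many possibilities for the restriction of $a$ to $\R^{J^c}$, and so for the coset
$aT$. Hence $Z$ is a countable union of $T$-orbits.

By Baire's theorem, there are $L'\in Z$ and a compact set $C\subset T$ such that $CL'$ has
nonempty interior in $Z$. By minimality the $T$-translates of this interior cover $Z$, and
by compactness finitely many of them do. So $T$ is a finite union of translates of
$C\Gamma$, and $\Gamma$ is cocompact. It is discrete because it stabilizes a lattice.

Since $|J|\ge2$, each $t\mapsto t_{jj}$ with $j\in J$ is a nontrivial character of $T$. A
lattice is not contained in finitely many hyperplanes, so some $\gamma\in\Gamma$ has
$\gamma_{jj}\ne1$ for all $j\in J$. Then $(\gamma-1)L'\subset L'$ spans $\R^J$.
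\end{proof}

\begin{prop}\label{prop:isolation}
A bounded proper quotient set of a lattice in $\Omega$ has at most two elements.
\end{prop}

\begin{proof}
Suppose that $J$ is such a set with $f=|J|\ge3$. Take $L'$ and $\Gamma$ from
Lemma~\ref{lem:periodic}. Then $\log\Gamma$ is a lattice in the $(f-1)$-dimensional
Euclidean space $\mathfrak t=\log T_J$. Conjugation by $\exp u$, for $u\in\mathfrak t$,
multiplies the $(i,j)$ entry of a matrix by $\exp\alpha_{ij}(u)$, where
$\alpha_{ij}(u)=u_i-u_j$. Let $S$ be the set of pairs $(i,j)$ for which $\alpha_{ij}\neq0$
on $\mathfrak t$. These are the pairs with $i\ne j$ and at least one index in $J$.

\smallskip
\emph{Step 1: $\alpha_{ij}(\log\Gamma)$ is dense in $\R$ for $(i,j)\in S$.}
The lattice $N=L'\cap\R^J$ in $\R^J$ has a compact $T_J$-orbit. Hence no nonzero vector of
$\Q N$ has a zero coordinate in $J$, since $T_J$ could make such a vector arbitrarily short.

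Let $E$ be the $\Q$-algebra of diagonal operators on $\R^J$ generated by $\Gamma$. For a
fixed nonzero $x\in N$, the map $b\mapsto bx$ embeds $E$ in $\Q N$. It follows that
$\dim_\Q E\le f$ and that nonzero elements of $E$ have no zero diagonal entry. Thus $E$ is
a number field, each diagonal entry is an embedding of $E$, and $\Gamma$ is a group of
algebraic units in $E$ of rank $f-1$.

If exactly one of $i,j$ lies in $J$, then $\alpha_{ij}$ is injective on $\log\Gamma$. If
both do, its kernel comes from units of the proper subfield $\{b\in E:b_{ii}=b_{jj}\}$, and
so has rank at most $f/2-1$ by Dirichlet's theorem. In both cases the image has rank at
least $f/2>1$, and is therefore dense.

\smallskip
\emph{Step 2: expanding a perturbation of $L'$.}
Since $L'\in\Omega$, there are $g_n\to1$ with $g_nL'\in\mathcal T$. Multiplying on the left
by elements of $A$, we may assume that all diagonal entries of $g_n$ are $1$. The subspace
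$\R^{J^c}$ is nonzero, proper and $L'$-rational, whereas $g_nL'$ is irrational. So $g_n$
does not preserve $\R^{J^c}$, and $(g_n)_{ij}\ne0$ for some $(i,j)\in S$.

Put $\eta=1/(2d)$. Let $\rho_n$ be the largest real number such that
\begin{equation}\label{eq:rho}
|(g_n)_{ij}|\le\eta\exp(-\rho_n\|\alpha_{ij}\|)\qquad\text{for all }(i,j)\in S,
\end{equation}
where $\|\cdot\|$ is the dual norm on $\mathfrak t^*$. Then $\rho_n\to\infty$. On a
subsequence, equality holds in \eqref{eq:rho} for a fixed pair $(i_0,j_0)$. Put
$\alpha=\alpha_{i_0j_0}$, and let $v\in\mathfrak t$ be the unit vector with
$\alpha(v)=\|\alpha\|$.

Let $c$ be the covering radius of $\log\Gamma$, and choose $u_n\in\log\Gamma$ within
distance $c$ of $(\rho_n-c)v$. For large $n$ we have $|u_n|\le\rho_n$ and
$|u_n-\rho_nv|\le2c$. The matrices $g_n'=\exp(u_n)g_n\exp(-u_n)$ satisfy
$g'_nL'=\exp(u_n)g_nL'\in\Omega$. Their off-diagonal entries outside $S$ tend to $0$. Their
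entries in $S$ have absolute value at most $\eta$, and satisfy
\[
|(g_n')_{ij}|\ll\exp\bigl(-\rho_n(\|\alpha_{ij}\|-\alpha_{ij}(v))\bigr),\qquad
|(g'_n)_{i_0j_0}|\ge\eta\exp(-2c\|\alpha\|).
\]
So a subsequence of $g_n'$ converges to a matrix $1+Y$, where $Y\ne0$, all
$|Y_{ij}|\le\eta$, and $Y_{ij}=0$ unless $\alpha_{ij}=c_{ij}\alpha$ for some $c_{ij}>0$.

\smallskip
\emph{Step 3.}
For $0<s\le1$, let $Y(s)$ be obtained from $Y$ by multiplying each nonzero entry $Y_{ij}$
by $s^{c_{ij}}$. The matrices $1+Y(s)$ are invertible by the choice of $\eta$, and
$(1+Y)L'\in\Omega$ because $\Omega$ is closed. Conjugating by $\Gamma$ shows that
$(1+Y(s))L'\in\Omega$ whenever $\log s\in\alpha(\log\Gamma)$. By Step~1, this then holds
for all $s\in(0,1]$.

The matrices $1+Y(s)$ are distinct and have all diagonal entries equal to $1$, so they lie
in distinct cosets $Ag$. This contradicts Lemma~\ref{lem:count}.
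\end{proof}

\section{The sign obstruction and the proof of Theorem \ref{thm:geom}}

Let $h$ be the least size of a quotient set of a lattice in $\Omega$. Thus $1\le h\le d$.

\begin{lemma}\label{lem:h}
Suppose that $h<d$. Then $h\le2$. Moreover, if $J\subsetneq J'$ are quotient sets of a
lattice $L\in\Omega$ and $|J|=h$, then $|J'\setminus J|\ge h$.
\end{lemma}

\begin{proof}
A quotient set of size $h$ is bounded, by Lemma~\ref{lem:unbounded} and the minimality of
$h$. So $h\le2$ by Proposition~\ref{prop:isolation}.

The second claim is trivial if $h=1$. Otherwise take $L'$ from Lemma~\ref{lem:periodic}.
Both $\R^{(J')^c}$ and $\R^J$ are $L'$-rational, by parts (a) and (c). So is their sum.
Hence $J'\setminus J$ is a quotient set of $L'$, and has at least $h$ elements.
\end{proof}

\begin{prop}\label{prop:sign}
If $h<d$, then $d=2h$.
\end{prop}

\begin{proof}
Put $k=d-h$.

\smallskip
\emph{Step 1: there is a regular sequence in $\mathcal T$ with a gap at $k$ whose
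$k$-dimensional limit subspace contains no coordinate vector.}
By \eqref{eq:contract}, the ratio $\lambda_{k+1}/\lambda_k$ is unbounded on $\Omega$, and
hence on $\mathcal T$. After scaling, we can thus find $L\in\mathcal T$ with
$\lambda_{k+1}(L)=1$ and with $\delta=\lambda_k(L)<1/(2d)$ arbitrarily small.

Let $W$ be the $k$-dimensional span of the vectors of $L$ of length at most $\delta$. Every
vector of $L\setminus W$ has length at least $1$, and every point of $W$ is within $1/2$ of
$L\cap W$. Hence $\dist(x,W)\ge1/2$ for $x\in L\setminus W$.

Since $L$ is irrational, the numbers $c_i=\dist(\ee_i,W)$ lie in $(0,1]$. Put
$a=\diag(c_i)\in A$. For $z\in\R^d$ we have $\dist(z,W)\le\sum_ic_i|z_i|\le\sqrt d\,|az|$.
Applying this to $z-w$ for all $w\in W$ gives
\[
\dist(z,W)\le\sqrt d\,\dist(az,aW).
\]
So all vectors of $aL\setminus aW$ have length at least $1/(2\sqrt d)$, whereas $aW$ is
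spanned by vectors of $aL$ of length at most $\delta$. Taking $z=\ee_i$ gives
$\dist(\ee_i,aW)\ge1/\sqrt d$. Now let $\delta\to0$ and take a regular subsequence of the
lattices $aL$.

\smallskip
For this sequence let $k=k_s$, and put $V=V^s$, $V'=V^{s-1}$ and $f=\dim V-\dim V'$. By
Proposition~\ref{prop:flag}(a), some lattice in $\Omega$ has nested quotient sets of sizes
$h$ and $h+f$. Lemma~\ref{lem:h} gives $f\ge h$.

\smallskip
\emph{Step 2: $f=h$.}
Let $I'$ be any basis set for $V'$, let $U=[d]\setminus I'$, and put $N=V\cap\R^U$. Then
$|U|=h+f$ and $V=V'\oplus N$.

If $S\subset U$ is a basis set for $N$, then $I'\cup S$ is a basis set for $V$. By
Proposition~\ref{prop:flag}(b), the vectors $p^i\in N$ $(i\in S)$ defined by
$\pi_S(p^i)=\ee_i$ are nonnegative. This holds for every choice of $S$.

These vectors have disjoint supports. Indeed, suppose that $p^i_l>0$ and $p^j_l>0$ with
$i\ne j$. Then $l\notin S$, and $(S\setminus\{i\})\cup\{l\}$ is another basis set for $N$.
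Its vector with index $j$ is $p^j-(p^j_l/p^i_l)p^i$. This has negative $i$-th coordinate,
a contradiction.

As $V$ contains no coordinate vector, each of the $f$ supports has at least two elements.
So $2f\le h+f$. Hence $f=h$, and the supports partition $U$ into $h$ pairs.

\smallskip
\emph{Step 3: $V'=0$.}
For $l\in[d]$, let $\nu_l$ be the unit vector in the direction of the orthogonal projection
of $\ee_l$ to $V^\perp$. This projection is nonzero by Step~1. If $\{l,l'\}$ is one of the
pairs from Step~2, then a positive combination of $\ee_l$ and $\ee_{l'}$ lies in $V$, so
$\nu_{l'}=-\nu_l$. Since $\R^d=V'\oplus\R^U$, the $\nu_l$ with $l\in U$ span the
$h$-dimensional space $V^\perp$. They therefore consist of a basis and its negatives. In
particular, for \emph{every} basis set $I'$ for $V'$,
\begin{equation}\label{eq:nu}
\text{the vectors $\nu_l$, $l\notin I'$, are distinct and have sum $0$.}
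\end{equation}

Suppose that $V'\ne0$, and fix $I'$ and $U$ as above. For $i\in I'$, let $v^i\in V'$ be the
vector with $\pi_{I'}(v^i)=\ee_i$. If $v^i_l\ne0$ for some $l\in U$, then
$(I'\setminus\{i\})\cup\{l\}$ is also a basis set for $V'$. Comparing the two sums in
\eqref{eq:nu} gives $\nu_i=\nu_l$. By distinctness there is at most one such $l$, and there
is at least one because $\ee_i\notin V$. Thus $v^i=\ee_i+c\,\ee_l$ for some $c\ne0$. Since
$v^i\in V$ and $\nu_i=\nu_l$, we must have $c<0$.

Every $x\in V'$ equals $\sum_{i\in I'}x_iv^i$. If the $x_i$ with $i\in I'$ are nonnegative
and not all zero, it follows that $x$ has a negative coordinate in $U$. So $V'$ contains no
nonzero nonnegative vector. But $V'\supset V^1$, which contains such a vector by
Proposition~\ref{prop:flag}(b). This contradiction shows that $V'=0$, and so $d=h+f=2h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
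Suppose that $\lambda_d/\lambda_1$ is unbounded on $\mathcal T$. Then some regular sequence
in $\mathcal T$ has a gap, so $h<d$ by Proposition~\ref{prop:flag}(a). Lemma~\ref{lem:h}
and Proposition~\ref{prop:sign} give $d=2h\le4$. As $d\ge3$, we have $d=4$ and $h=2$. This
proves the first assertion.

Suppose further that $\lambda_2/\lambda_1$ is unbounded. By
Proposition~\ref{prop:flag}(a), some lattice in $\Omega$ has a quotient set of size $3$.
This set is not bounded, by Proposition~\ref{prop:isolation}. By Lemma~\ref{lem:unbounded},
some lattice in $\Omega$ has quotient sets $J_1\subsetneq J_2$ with $|J_2|=3$. Then
$|J_1|=2=h$ and $|J_2\setminus J_1|=1$, contrary to Lemma~\ref{lem:h}.
\end{proof}

This completes the proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:quartic}(a).

\section{Counting quartic fields}

We prove Theorem~\ref{thm:quartic}(b). By part (a), it suffices to count the
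$K\in\mathcal K$ that contain a fixed real quadratic field $F$. Embed $F$ in the ring
$\R^2$, equipped with the maximum norm, and fix a totally positive unit
$u=(\omega,\omega^{-1})$ of $\co_F$ with $\omega>1$. Implied constants may depend on
$F,u,r,\kappa$ and $\eps$.

\subsection*{Step 1: reduction to square roots}
The elements of $\co_K$ with trace zero to $F$ form an $\co_F$-module $\co_K^-$ of rank
one, and $2\co_K\subset\co_F+\co_K^-$. By finiteness of the class group of $F$, the module
$\co_K^-$ has a free submodule of bounded index. Hence $K=F(\sqrt D)$ for some
$D\in\co_F^+$ such that the index of $\co_F[\sqrt D]$ in $\co_K$ divides an integer $s$
depending only on $F$. Comparing discriminants gives $D_1D_2\ll\disc_K$.

Multiplying the quadratic form by $s$ shows that the lattice
\[
L_D=\{(a+b\sqrt D,\ a-b\sqrt D):a,b\in\co_F\}\subset\R^2\times\R^2
\]
is $(4r,s\kappa)$-admissible, where $\sqrt D=(\sqrt{D_1},\sqrt{D_2})$. Let $\mathcal D$ be
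the set of all $D\in\co_F^+$ with this property. Since $L_{u^2D}=L_D$, it is stable under
multiplication by $u^{\pm2}$. So we may assume that $D$ belongs to
\[
\mathcal D_m=\{D\in\mathcal D:\ \omega^m\le\sqrt{D_i}\le\omega^{m+2}\text{ for }i=1,2\}
\]
for an integer $m\ge-2$ with $\omega^{4m}\ll\disc_K$. Each $\mathcal D_m$ is finite. It
therefore suffices to show that $\#\mathcal D_m\ll\exp(4\eps m)$ for every $\eps>0$ and all
large $m$.

\subsection*{Step 2: a countable limit set}
Let $\mathbb T=\R^2/\co_F$, and let $\|z\|$ denote the distance from $z\in\mathbb T$ to
$0$. For $\sigma\in\{(1,1),(1,-1)\}$, let $y_\sigma(D)\in\mathbb T$ be the class of
$\sigma\sqrt D$. Let $Z$ be the set of all limits of $y_\sigma(D)$, for either $\sigma$,
along sequences in $\mathcal D$ with $\min(D_1,D_2)\to\infty$. Then $Z$ is compact and
$uZ=Z$.

We claim that $Z$ is countable. Along such a sequence, write $\sigma\sqrt D=\beta_D+y_D$
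with $\beta_D\in\co_F$ and $y_D\to y$ in $\R^2$. Up to a permutation of the coordinates,
$L_D$ consists of the vectors $(x,\,x-2b\sigma\sqrt D)$ with $x=a+by_D$ and
$a,b\in\co_F$. Divide the second component by $2\sqrt D$ and pass to the limit. By
Lemma~\ref{lem:limit}, the lattice
\[
\{(a+by,\,-\sigma b):a,b\in\co_F\}
=\begin{pmatrix}1&y\\0&-\sigma\end{pmatrix}(\co_F\times\co_F)
\]
is admissible. Different $y$ give matrices in different cosets $Ag$, so the claim follows
from Lemma~\ref{lem:count}.

\subsection*{Step 3: zero entropy}
Every ergodic invariant probability measure for a homeomorphism of a countable compact
metric space is carried by a periodic orbit. By the variational principle
\cite[\S8.2]{Wa}, multiplication by $u$ on $Z$ has topological entropy zero. Put
$\rho=1/(2+2\omega)$. Then for some $N\ge1$, the set $Z$ is covered by at most
$\exp(\eps N)$ open sets of the form
\[
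B(z)=\{y\in\mathbb T:\ \|u^j(y-z)\|<\rho\text{ for }0\le j<N\}.
\]
(This is trivial if $Z$ is empty.) By the definition of $Z$ and the compactness of
$\mathbb T$, there is an integer $M$ such that $y_\sigma(D)$ lies in one of these sets
whenever $D\in\mathcal D$ and $\sqrt{D_1},\sqrt{D_2}\ge\omega^M$.

Let $m$ be large and put $n=m-M$. For $D\in\mathcal D_m$ and $|j|\le n$, the point
$u^jy_\sigma(D)=y_\sigma(u^{2j}D)$ lies in one of the sets of our cover. Record one such
set for each $\sigma$ and each $j\in[-n,n]$ divisible by $N$. There are
$O(\exp(4\eps m))$ possible records. It remains to show that each record arises from $O(1)$
elements of $\mathcal D_m$.

Suppose that $D,D'\in\mathcal D_m$ have the same record, and put
$z=y_\sigma(D)-y_\sigma(D')$. For $|j|\le n-N$, the point $u^jz$ has a lift $z_j\in\R^2$ of
norm less than $2\rho$. The differences $z_{j+1}-uz_j$ lie in $\co_F$ and have maximum norm
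less than $1$, so they vanish. Thus $z_j=u^jz_0$. Taking $j=\pm(n-N)$ gives
$\|z\|\ll\omega^{-m}$.

Write $\sqrt D-\sqrt{D'}=(\delta_1,\delta_2)$. We have shown that both
$(\delta_1,\delta_2)$ and $(\delta_1,-\delta_2)$ are within $O(\omega^{-m})$ of $\co_F$.
Adding them gives
\[
(2\delta_1,0)=\beta+O(\omega^{-m}),\qquad\beta\in\co_F.
\]
Here $|\beta_1|\ll\omega^m$ and $|\beta_2|\ll\omega^{-m}$. So $u^{-m}\beta$ is bounded, and
there are $O(1)$ possibilities for $\beta$. Subtracting instead of adding treats $\delta_2$
in the same way.

Hence, for fixed $D'$, the point $\sqrt D$ lies in one of $O(1)$ squares of side
$O(\omega^{-m})$. Since $\sqrt{D_i}\ll\omega^m$, the element $D\in\co_F$ lies in one of
$O(1)$ squares of side $O(1)$. This leaves $O(1)$ possibilities, and proves
Theorem~\ref{thm:quartic}(b).\qed

\section{Quartic orders with a universal form of rank 12}

We prove Theorem~\ref{thm:example}. Let $F=\Q(\sqrt5)$ and $\varphi=(1+\sqrt5)/2$. By a
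theorem of Maa\ss\ \cite{Ma}, every element of $\co_F^+$ is a sum of three squares in
$\co_F$. For $n\ge2$ put $\eta=\varphi^{2n}$ and $t=\eta+\eta^{-1}\in\Z$, so that $t\ge7$.
Define
\[
f(x)=x^2-(1+\eta-\eta^{-1})x+\eta,\qquad \co=\co_F[x]/(f)=\co_F[\theta].
\]
The discriminant of $f$ is $(t-3)(t+1)>0$. Since $f(0)=\eta$ and $f(1)=\eta^{-1}$, both
$\theta$ and $\theta-1$ are units.

At the real place of $F$ where $\varphi>0$, the roots of $f$ have sum greater than $2$, and
$f(1)>0$. So they satisfy $\theta_1>\theta_2>1$. At the other place, where $\varphi<0$,
they have negative sum and positive product. So they satisfy $\theta_3<\theta_4<0$. Hence
\[
\alpha=\varphi\theta,\qquad\beta=\varphi(\theta-1)
\]
are totally positive units.

For totally positive $\xi\in\co$, put
$\Log\xi=(\log(\xi_1/\xi_2),\log(\xi_3/\xi_4))$. Writing $\Log\alpha=(a_1,a_2)$ and
$\Log\beta=(b_1,b_2)$, the inequalities for the roots give $0<a_1<b_1$ and $0<b_2<a_2$. So
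$\Log$ maps $G=\langle\alpha,\beta\rangle$ isomorphically onto a lattice in $\R^2$. In
particular $\alpha,\beta,\varphi^2$ are multiplicatively independent. An order in
$F\times F$ has unit rank $2$, so $f$ is irreducible over $F$. Thus $\co$ is an order in a
totally real quartic field. Its discriminant is $25(t-3)^2(t+1)^2$, so different $n$ give
different orders.

We claim that the form
\begin{equation}\label{eq:form}
\sum_{g\in\{1,\alpha,\beta,\alpha\beta\}}g\,(x_g^2+y_g^2+z_g^2)
\end{equation}
is universal over $\co$.

The plane is tiled by the triangles with vertex sets $\Log\{g,g\alpha,g\beta\}$ and
$\Log\{g\alpha,g\beta,g\alpha\beta\}$, for $g\in G$. If $\Log v$ and $\Log w$, with
$v,w\in G$, are two vertices of one triangle, then $\{v,w\}$ is a $G$-multiple of
$\{1,\alpha\}$, $\{1,\beta\}$ or $\{\alpha,\beta\}$. Therefore $v,w$ form an $\co_F$-basis
of $\co$ and lie in different classes of $G/G^2$.

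Every triangle is covered by the three closed axis-parallel rectangles that have its sides
as diagonals. To see this, take an interior point that shares no coordinate with a vertex.
The vertices do not all lie in an open half-plane bounded by a line through this point, so
two of them lie in opposite quadrants around it. Such points are dense in the triangle, and
the rectangles are closed.

Now let $\xi\in\co^+$. Choose $v,w$ as above such that $\Log\xi$ lies in the rectangle with
opposite corners $\Log v$ and $\Log w$. Write $\xi=av+bw$ with $a,b\in\co_F$. The positive
vectors $(v_1,v_2)$ and $(w_1,w_2)$ are linearly independent, and $\xi_1/\xi_2$ lies
between $v_1/v_2$ and $w_1/w_2$. So $a,b\ge0$ at the first place of $F$. The same argument
applies at the second place.

Thus each of $a,b$ is zero or totally positive, and hence a sum of three squares in
$\co_F$. Up to factors in $G^2$, the units $v,w$ are two different elements of
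$\{1,\alpha,\beta,\alpha\beta\}$. So \eqref{eq:form} represents $\xi$.\qed

\begin{remark}\label{rem:maximal}
If $(t-3)(t+1)$ is squarefree and prime to $5$, then the discriminant of $f$ generates a
squarefree ideal of $\co_F$, and $\co$ is maximal. For example, $n=6$ gives $t=322$ and
$(t-3)(t+1)=11\cdot17\cdot19\cdot29=103037$. Hence $m(\Q(\sqrt5,\sqrt{103037}))\le12$. If
this condition holds for infinitely many $n$, then infinitely many quartic fields have
$m(K)\le12$. We do not know how to prove that it does.
\end{remark}

\end{document}
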